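\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Vect}{Vect}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Chern classes classify projective modules after adjoining radicals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

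\begin{abstract}
We classify the projective modules of every rank over any commutative ring in
which all elements have roots of all orders. A module of rank $r$ is determined
by its determinant and its rational Chern classes $c_2,\dots,c_r$, and these
invariants can be prescribed freely. Consequently, over an arbitrary commutative
ring and in every rank, rational Chern classes decide whether the cancellation,
splitting and efficient generation problems can be solved by adjoining finitely
many radicals. In positive characteristic a finite \'etale extension suffices.
We also show that a topological vector bundle on a smooth complex affine variety
becomes algebraic on a finite cover exactly when its rational Chern classes are
algebraic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem about vector bundles on an affine scheme is to say how much of a
bundle is determined by its class in $K_0$ and its Chern classes. When the rank
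exceeds the dimension $d$, the theorems of Serre and Bass give a complete answer
\cite{Bass}. For smooth affine varieties over an algebraically closed field, the
top Chern class decides splitting in rank $d$ \cite{Murthy} and, in
characteristic zero, in rank $d-1$ \cite{ABH}. Bundles of rank $d-1$ are
cancellative under a hypothesis on the characteristic \cite{FRS,Fasel}, whereas
cancellation can fail in rank $d-2$ \cite{MK}.

Each further decrease of the rank brings in another non-stable $\A^1$-homotopy
sheaf of the special linear tower. Liu and Yang \cite{LY} study the second and
third of these layers. They obtain criteria for splitting in corank two and,
following \cite{AOSS}, for generating a module of rank $r$ by $r+d-3$ elements.
For a general variety their criteria involve secondary obstructions or
cohomological vanishing hypotheses. The higher layers contain the unstable
homotopy groups of spheres, so one cannot hope to compute them all.

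In this paper we treat all the layers at once, over every commutative ring, by
allowing a finite extension of the simplest kind. We show that the non-stable
obstructions disappear once finitely many radicals are adjoined. What remains is
exactly the information carried by rational Chern classes.

\subsection*{Main results}

A \emph{radical extension} of a commutative ring $A$ is an algebra obtained by
finitely many steps of the form $R\subset R[t]/(t^m-a)$, with $a\in R$ and
$m\geq1$. It is a free $A$-module of finite positive rank. A ring is
\emph{root-closed} if each of its elements is an $m$-th power for every
$m\geq1$. Absolute integral closures of domains are examples.

We write $K_0(A)^{(i)}\subset K_0(A)_\Q$ for the Adams eigenspace of weight $i$,
and $c_i(P)\in K_0(A)^{(i)}$ for the rational Chern classes of a projective
module $P$. For a smooth affine variety $X$ these are the usual classes in
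$CH^i(X)_\Q$. Let $\Vect_r(A)$ be the set of isomorphism classes of projective
modules of rank $r$.

\medskip\noindent
\textbf{Theorem A.}
Let $A$ be a root-closed ring and let $r\geq1$. Then
\[
(\det,c_2,\dots,c_r):\ \Vect_r(A)\longrightarrow
\Pic(A)\times\prod_{i=2}^rK_0(A)^{(i)}
\]
is a bijection. In particular, stably isomorphic projective $A$-modules are
isomorphic.

\medskip
This is Theorems~\ref{thm:unique} and~\ref{thm:exist}. It has the following
consequence for arbitrary rings. The Segre classes are $s_i(P)=c_i(-[P])$.

\medskip\noindent
\textbf{Theorem B.}
Let $A$ be a commutative ring, and let $P,Q$ be projective modules of rank $r$.
\begin{enumerate}
\item Suppose $\det P\cong\det Q$. Then $P$ and $Q$ become isomorphic over a
radical extension if and only if $[P]-[Q]$ is torsion in $K_0(A)$.
\item Suppose $r\geq2$. Then $P$ acquires a free summand of rank one over a
radical extension if and only if $c_r(P)=0$.
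\item Suppose $N>r$. Then $P$ is generated by $N$ elements over a radical
extension if and only if $s_i(P)=0$ for all $i>N-r$.
\end{enumerate}

\medskip
See Theorem~\ref{thm:radical}. The three conditions are necessary for a solution
over any finite locally free cover. The cover can be chosen with good geometric
properties.

\medskip\noindent
\textbf{Theorem C.}
If $A$ is an $\F_p$-algebra, Theorem~B holds with finite \'etale covers in place
of radical extensions. If $A$ is smooth over a field of characteristic zero, it
holds with finite flat covers by smooth affine varieties.

\medskip
This is Theorem~\ref{thm:etale}. For instance, on every affine scheme of
characteristic $p$, two stably isomorphic vector bundles become isomorphic on a
finite \'etale cover. The last result concerns complex realization.

\medskip\noindent
\textbf{Theorem D.}
Let $X$ be a smooth complex affine variety and let $\mathcal E$ be a topological
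complex vector bundle on $X(\C)$, of any rank. There is a finite surjective
morphism $Y\to X$ such that $\mathcal E$ admits an algebraic structure on $Y$ if
and only if every $c_i(\mathcal E)\in H^{2i}(X(\C),\Q)$ is the class of an
algebraic cycle with rational coefficients.

\medskip
This is Theorem~\ref{thm:top}. On $X$ itself, algebraicity of the Chern classes
is insufficient already for rank two bundles on fourfolds \cite{AFH19}. For even
cellular affine varieties, Asok, Bachmann and Hopkins prove that algebraic and
topological bundles agree \cite{ABHsurvey}.

\subsection*{Suslin's theorem and the rational special linear tower}

Our one non-stable input is Suslin's factorial theorem \cite{Suslin}. It implies
at once that stably \emph{free} modules over a root-closed ring are free. The
difficulty lies in cancelling against a module that is not free. Twisted forms
of Suslin's theorem have been used near the top rank, by Bhatwadekar
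\cite{Bhatwadekar} and Fasel \cite{Fasel}.

The closest earlier work is that of Asok, Fasel and Hopkins \cite{AFH22}. Over a
field that is not formally real, they use Suslin matrices to split $SL_n$
rationally as a product of motivic spheres, and they identify these spheres with
rational Eilenberg--Mac\,Lane spaces. Our decomposition of matrices in
Section~3 is modelled on their splitting. Their theorem describes a localization
of the $\A^1$-homotopy category. Theorem~A classifies actual modules, and it
needs no base field, regularity or finiteness.

For the proof we stratify $\Spec A$ so that the given modules are free on each
stratum, and we extend an isomorphism across one stratum at a time. Each step is
an approximation problem for a matrix in $SL_r$. Suslin's construction takes a
root of a coordinate that \emph{vanishes} at the base point. It can therefore be
applied to matrices close to the identity without moving them far. This
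observation reduces the approximation problem to relative $K_0$, where only the
weights $2,\dots,r$ occur.

\subsection*{Scope and organization}

We do not decide cancellation or splitting over the original ring, where torsion
obstructions do occur, and we do not find the least degree of the extension. Two
hypotheses cannot be dropped. The scheme must be affine, and Theorem~C has no
\'etale version in characteristic zero; see Remark~\ref{rem:sharp}.

Section~2 sets up rational Chern classes, relative $K_0$ and patching. Section~3
studies the special linear tower over a root-closed ring and proves the
approximation theorem. Section~4 proves Theorem~A. Section~5 deduces Theorems~B,
C and~D.

\section{Preliminaries}

This section fixes notation and records the elementary $K$-theory that we need.

\subsection{Basic notation}

Rings are commutative. Projective modules are finitely generated and of constant
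rank. We write $\Um_n(R)$ for the set of unimodular rows of length $n$, and
$e_1,\dots,e_n$ for the standard rows. The class in $K_1(R)$ of an automorphism
$g$ is $[g]$, and $K_1$ is written additively. For a unit $u$, put
$D(u)=\operatorname{diag}(u,1,\dots,1)$. Recall that a matrix in $SL_n(R)$ which
is congruent to $1$ modulo the Jacobson radical lies in the elementary group
$E_n(R)$.

Quotients and localizations of root-closed rings are root-closed. Every ring $A$
has a root-closed extension $A^{\mathrm{rad}}$ which is a filtered union of
radical extensions. To construct it, adjoin a root of $t^m-a$ for every pair
$(a,m)$, and repeat this countably many times.

\begin{lemma}\label{lem:det}
Let $\mathfrak a$ be an ideal contained in the Jacobson radical of $R$, and let
$P$ be projective of positive rank. Every element of $1+\mathfrak a$ is the
determinant of an automorphism of $P$ congruent to $1$ modulo $\mathfrak a$.
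\end{lemma}

\begin{proof}
Choose $p_j\in P$ and $f_j\in P^\vee$ such that the elements $a_j=f_j(p_j)$ have
sum $1$. For $t\in\mathfrak a$ put $v_j=1+t(a_1+\dots+a_j)$, with $v_0=1$. The
automorphism $p\mapsto p+tv_{j-1}^{-1}f_j(p)p_j$ has determinant $v_j/v_{j-1}$.
The product of these automorphisms has determinant $1+t$.
\end{proof}

\subsection{Weights and Chern classes}

For every ring $A$ there is a natural grading
\[
K_0(A)_\Q=\bigoplus_{i\geq0}K_0(A)^{(i)},
\]
where $K_0(A)^{(i)}$ is the eigenspace on which the Adams operation $\psi^2$
acts by $2^i$; see \cite[\S II.4]{Weibel} and \cite{FL}. Here
$\psi^2[P]=[P\otimes P]-2[\Lambda^2P]$. We write $\ch_i(\xi)$ for the component
of weight $i$ of a class $\xi$, and we define its Chern classes by
\[
\sum_{i\geq0}c_i(\xi)t^i
=\exp\Bigl(\sum_{i\geq1}(-1)^{i-1}(i-1)!\,\ch_i(\xi)\,t^i\Bigr).
\]
The Whitney formula holds. By the splitting principle, $c_1(P)=c_1(\det P)$ and
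$c_i(P)=0$ for $i>\operatorname{rk}P$. The tuples $(c_1,\dots,c_r)$ and
$(\ch_1,\dots,\ch_r)$ determine each other. It is therefore enough to prove
Theorem~A with $\ch_i$ in place of $c_i$. For a smooth affine variety $X$ over a
field, the Chern character identifies $K_0(X)^{(i)}$ with $CH^i(X)_\Q$
\cite[\S15.2]{Fulton}.

\subsection{The relative Grothendieck group}

For an ideal $I\subset A$, let $K_0(A,I)$ be the kernel of the map
$K_0(A\times_{A/I}A)\to K_0(A)$ induced by the first projection. The group
$K_0(A,I)_\Q$ inherits the grading. Maps of pairs preserve this grading, and so
does the map $K_0(A,I)\to K_0(A)$ induced by the second projection. We have
$K_0(A,A)=K_0(A)$.

An isomorphism $\phi:P/IP\to Q/IQ$ defines by Milnor patching a projective
module $M(\phi)$ over $A\times_{A/I}A$. Put
\[
d(\phi)=[M(\phi)]-[M(1_{P/IP})]\in K_0(A,I).
\]
Its image in $K_0(A)$ is $[Q]-[P]$. The class $d(\phi)$ is additive for
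compositions and direct sums, and it vanishes if $\phi$ lifts to an isomorphism
$P\to Q$. For an automorphism $\alpha$ of $P/IP$ one has
$d(\alpha)=\partial[\alpha]$, where
\[
\partial:K_1(A/I)\longrightarrow K_0(A,I)
\]
is the boundary homomorphism. These facts are standard; see
\cite[\S\S2--4]{Milnor} and \cite[Chapters~II and~III]{Weibel}.

\begin{lemma}\label{lem:relative}
\leavevmode
\begin{enumerate}
\item Every element of $K_0(A,I)$ equals $d(\theta)$ for some isomorphism
$\theta:(A/I)^n\to Q/IQ$. If $d(\theta)=0$, then $\theta\oplus1_k$ lifts to an
isomorphism $A^{n+k}\to Q\oplus A^k$ for some $k$.
\item Let $J\subset I$. Every element in the kernel of $K_0(A,J)\to K_0(A,I)$
equals $\partial[h]$ for some $h\in GL_n(A/J)$ congruent to $1$ modulo $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the given element as $[M]-n$. After adding a free module, the pullback of
$M$ along the first projection is free, and then $M=M(\theta)$ for some
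$\theta$. If $d(\theta)=0$, then $M(\theta\oplus1_k)$ is free for some $k$. A
basis consists of $\alpha\in GL_{n+k}(A)$ and an isomorphism
$\gamma:A^{n+k}\to Q\oplus A^k$ with $\gamma\equiv(\theta\oplus1_k)\alpha$
modulo $I$. So $\gamma\alpha^{-1}$ is the required lift.

For (2), write the element as $d(\theta)$ with $\theta$ defined modulo $J$. By
(1), after stabilization there is an isomorphism $\Theta:A^n\to Q$ congruent to
$\theta$ modulo $I$. Take $h=\Theta^{-1}\theta$.
\end{proof}

\subsection{Patching along a principal divisor}\label{subsec:patch}

Let $B$ be a ring, let $s\in B$, and put
\[
C=(1+sB)^{-1}B.
\]
Then $s$ lies in the Jacobson radical of $C$, and $B/s^NB=C/s^NC$ for all $N$.
The square formed by $B,B_s,C,C_s$ is a filtered colimit of squares coming from
Zariski covers. Hence projective modules over $B_s$ and $C$, and their elements,
can be patched over $C_s$. In particular $B=B_s\times_{C_s}C$.

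Give $C_s$ the ring topology in which the images of the ideals $s^NC$ form a
basis of neighborhoods of zero. The image of $B_s$ is dense, and $GL_n(C_s)$ is
a topological group. Call $g\in SL_n(C_s)$ \emph{approximable} if it lies in the
closure of the image of $SL_n(B_s)$. The approximable matrices form a subgroup
which contains $E_n(C_s)$.

\begin{lemma}\label{lem:delta}
There is a homomorphism $\delta:K_1(C_s)\to K_0(B,sB)$, vanishing on the image
of $K_1(B_s)$, with the following properties.
\begin{enumerate}
\item Let $P,Q$ be projective $B$-modules with given bases of $P_s$ and $Q_s$.
If an isomorphism $\phi:P_C\to Q_C$ has matrix $g$ over $C_s$, then
$d(\phi\bmod s)=\delta[g]$.
\item If $g\in SL_n(C_s)$ and $\delta[g]=0$, then $1_k\oplus g$ is approximable
for some $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g\in GL_n(C_s)$, patch free modules to obtain a module $Q_g$ with
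trivializations $\tau$ over $B_s$ and $\theta$ over $C$ such that
$\tau^{-1}\theta=g$. Put $\delta(g)=d(\theta\bmod s)$. This is additive for
block sums and vanishes on identity matrices. It does not change when $g$ is
multiplied on the left by an element of $GL_n(B_s)$, or on the right by a matrix
over $C$ congruent to $1$ modulo $s$.

Given $\epsilon\in E_n(C_s)$, choose $\epsilon'\in E_n(B_s)$ so close to
$\epsilon$ that $g^{-1}\epsilon'^{-1}\epsilon g$ comes from a matrix over $C$
congruent to $1$ modulo $s$. Then $\delta(\epsilon g)=\delta(g)$. So $\delta$
descends to $K_1(C_s)$, where it is a homomorphism.

For (1), choose $P'$ with $P\oplus P'$ free, and let $\tau:P_s\to Q_s$ match the
given bases. The trivializations $\tau\oplus1$ and $\phi\oplus1$ identify
$Q\oplus P'$ with $Q_G$, where $G=\tau^{-1}\phi\oplus1$. Since $[G]=[g]$, we get
$d(\phi\bmod s)=\delta[g]$.

For (2), after stabilization Lemma~\ref{lem:relative}(1) gives a trivialization
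$\Theta$ of $Q_g$ congruent to $\theta$ modulo $s$. Then $g=g_1g_2$, where
$g_1=\tau^{-1}\Theta$ is defined over $B_s$, and $g_2=\Theta^{-1}\theta$ is
defined over $C$ and is congruent to $1$ modulo $s$. Thus
$[g_2]=[D(\det g_2)]$. As $\det g=1$, the class $[g]$ is the image of the class
of $g_1D(\det g_1)^{-1}\in SL(B_s)$. Hence $1_k\oplus g$ lies in
$SL_{n+k}(B_s)E_{n+k}(C_s)$ for large $k$.
\end{proof}

\section{The special linear tower over a root-closed ring}

In this section we attach a $K_1$-class of pure weight to a unimodular row, and
we decompose matrices into such classes. We then determine which matrices are
approximable.

\subsection{The Suslin classes}

Let $n\geq2$. Suslin's theorem \cite{Suslin} states the following: if
$(a_1,\dots,a_n)$ is a unimodular row over a commutative ring and $(n-1)!$
divides $m_1\cdots m_n$, then $(a_1^{m_1},\dots,a_n^{m_n})$ is the first row of
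an invertible matrix. Apply it to the coordinate ring
\[
R_n=\Z[x_1,\dots,x_n,y_1,\dots,y_n]/(x\cdot y-1)
\]
of the split quadric $Q_{2n-1}$. We obtain $\beta_n(x,y)\in SL_n(R_n)$ with
first row
\[
(x_1,\;x_2^{(n-1)!},\;x_3,\dots,x_n).
\]
The integral matrix $\beta_n(e_1,e_1)$ has first row $e_1$. After multiplying on
the left by its inverse, we may assume
\begin{equation}\label{eq:base}
\beta_n(e_1,e_1)=1.
\end{equation}

\begin{proposition}\label{prop:sigma}
Let $R$ be a ring and let $x\in\Um_n(R)$. The class
$\sigma_n(x)=[\beta_n(x,y)]\in K_1(R)$ is independent of the row $y$ with
$x\cdot y=1$. It has the following properties.
\begin{enumerate}
\item Replacing one entry of $x$ by its $m$-th power multiplies $\sigma_n(x)$ by
$m$.
\item If $x$ and $x'$ differ in a single entry, and $x\cdot y$ and $x'\cdot y$
are both units for some $y$, then $\sigma_n(x)=\sigma_n(x')$.
\item For $\beta=\beta_n(x,y)$ one has
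$[\beta\otimes\beta]-2[\Lambda^2\beta]=2^n[\beta]$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a regular ring $T$, put $U_T=\A^n_T\setminus0$. Let $\widetilde K_1(U_T)$ be
the kernel of restriction along the section $e_1$. By homotopy invariance, we
get the same kernel from any section joined to $e_1$ by a chain of affine lines
in $U_T$, for example from any $e_i$. The localization sequence and homotopy
invariance \cite{Quillen} give a natural isomorphism
\begin{equation}\label{eq:loc}
\widetilde K_1(U_T)\xrightarrow{\ \sim\ }
K_0(\A^n_T\text{ on }0)=K_0(T)\cdot\kappa,
\end{equation}
where $\kappa$ is the class of the Koszul complex of $(x_1,\dots,x_n)$.

The projection $\Spec R_n\to U_\Z$ is an affine-space bundle, so it induces an
isomorphism on $K_1$. By \eqref{eq:base}, $[\beta_n]$ is the pullback of a class
$\sigma\in\widetilde K_1(U_\Z)$. Therefore $\sigma_n(x)$ is the pullback of
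$\sigma$ along $x:\Spec R\to U_\Z$, and it does not depend on $y$.

The map raising one coordinate to the $m$-th power fixes $e_1$ and multiplies
$\kappa$ by $m$. By \eqref{eq:loc} it multiplies $\sigma$ by $m$. This proves
(1).

In the situation of (2), say that the rows differ in entry $j$. Reduction modulo
the other entries shows that $x'_j=vx_j+\sum_{i\ne j}t_ix_i$ for some
$t_i\in R$, where $v=(x'\cdot y)/(x\cdot y)$. Consider this substitution as an
automorphism of $\A^n_T$, with $T=\Z[v^{\pm1},t_i:i\neq j]$. It fixes $\kappa$.
For $i\ne j$ it sends $e_i$ to $e_i+t_ie_j$, which is joined to $e_i$ by a line
in $U_T$. So it fixes $\sigma$, by \eqref{eq:loc}.

It suffices to prove (3) over $R_n$. Both sides lie in $\widetilde K_1(U_\Z)$,
which maps isomorphically to $\widetilde K_1(U_{\F_2})$ by \eqref{eq:loc}. In
characteristic $2$ there are natural exact sequences
\[
0\to\Lambda^2V\to V\otimes V\to S^2V\to0,\qquad
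0\to F^*V\to S^2V\to\Lambda^2V\to0,
\]
where $F$ is Frobenius. So in characteristic $2$ the left side of (3) equals
$F^*[\beta]=\sigma_n(x_1^2,\dots,x_n^2)$. By (1) this is $2^n[\beta]$.
\end{proof}

\begin{corollary}\label{cor:pure}
Each of the homomorphisms $\partial$ and $\delta$ sends $\sigma_n(x)$ to a class
of pure weight $n$, and sends the class of a unit to a class of pure weight $1$.
\end{corollary}

\begin{proof}
Write $\Delta$ for either homomorphism. For $g\in GL_n$ we have
$\Delta[g]=[M_g]-n$, where $M_g$ is a module over the relevant fiber product
ring, obtained from $g$ by patching. Patching commutes with tensor products and
exterior powers. Hence
\[
\psi^2\Delta[g]=\Delta\bigl([g\otimes g]-2[\Lambda^2g]\bigr).
\]
For $g=\beta_n(x,y)$ this is $2^n\Delta[g]$, by
Proposition~\ref{prop:sigma}(3). For $g\in GL_1$ it is $2\Delta[g]$.
\end{proof}

\subsection{Decomposition of matrices near the identity}

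In the next two lemmas $B$ is a root-closed ring, $s\in B$, and $m,N\geq1$.
Taking $s=1$ removes all congruence conditions.

\begin{lemma}\label{lem:complete}
Let $x\in\Um_n(B)$ be congruent to $e_1$ modulo $s^{Nm(n-1)!}$. Then $x$ is the
first row of a matrix $b\in SL_n(B)$ with $b\equiv1\pmod{s^N}$. Moreover one can
arrange that $[b]=m[b']$, where $b'$ is a value of $\beta_n$ and
$b'\equiv1\pmod{s^N}$.
\end{lemma}

\begin{proof}
Write $x_2=s^{Nm(n-1)!}a$ and $a=z^{m(n-1)!}$. Put
\[
w=(x_1,(s^Nz)^m,x_3,\dots,x_n),\qquad w'=(x_1,s^Nz,x_3,\dots,x_n).
\]
These rows are unimodular and congruent to $e_1$ modulo $s^N$. If
$w\cdot\tilde y=1$, then $y=e_1+(1-x_1)\tilde y$ satisfies $w\cdot y=1$ and
$y\equiv e_1\pmod{s^N}$. Choose $y'$ for $w'$ in the same way. The matrices
$b=\beta_n(w,y)$ and $b'=\beta_n(w',y')$ are congruent to $1$ modulo $s^N$, by
\eqref{eq:base}. The first row of $b$ is $x$, and $[b]=m[b']$ by
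Proposition~\ref{prop:sigma}(1).
\end{proof}

\begin{lemma}\label{lem:decompose}
Put $N'=N\prod_{j=2}^n\bigl(m(j-1)!\bigr)$. If $g\in SL_n(B)$ is congruent to
$1$ modulo $s^{N'}$, then
\[
[g]=m\sum_{j=2}^n[b_j]\quad\text{in }K_1(B),
\]
where each $b_j\in SL_j(B)$ is a value of $\beta_j$ and
$b_j\equiv1\pmod{s^N}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:complete} to the first row of $g$, with
$N''=N'/(m(n-1)!)$ in place of $N$. The matrix $gb^{-1}$ has first row $e_1$.
Its lower right block $g'\in SL_{n-1}(B)$ is congruent to $1$ modulo $s^{N''}$,
and $[g]=m[b']+[g']$. Conclude by induction on $n$.
\end{proof}

\subsection{The approximation theorem}

Let $B$ be root-closed and keep the notation of
Subsection~\ref{subsec:patch}. The rings $B_s$, $C$ and $C_s$ are then
root-closed as well.

\begin{proposition}\label{prop:destab}
If $g\in SL_n(C_s)$ and $\delta[g]=0$, then $g$ is approximable.
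\end{proposition}

\begin{proof}
By Lemma~\ref{lem:delta}(2) and induction, it suffices to show that $g$ is
approximable whenever $1\oplus g$ is. Fix $N\geq1$, and choose
$h\in SL_{n+1}(B_s)$ close to $1\oplus g$. We may assume that the first row of
$h$ maps into the image of $e_1+s^{N\cdot n!}C^{n+1}$. Since
$B=B_s\times_{C_s}C$, this row comes from a row $x$ over $B$ which is congruent
to $e_1$ modulo $s^{N\cdot n!}$. The row $x$ is unimodular over $B_s$ and modulo
$s$, hence over $B$.

By Lemma~\ref{lem:complete}, $x$ is the first row of some $b\in SL_{n+1}(B)$
with $b\equiv1\pmod{s^N}$. Then $hb^{-1}$ has first row $e_1$, so its lower
right block lies in $SL_n(B_s)$. This block is arbitrarily close to $g$ when $N$
is large and $h$ is close enough to $1\oplus g$.
\end{proof}

The next proposition removes torsion. The idea is to raise one coordinate to a
power and then to extract a root of a different coordinate.

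\begin{proposition}\label{prop:torsion}
Let $n\geq2$ and $x\in\Um_n(C_s)$. If $\delta\sigma_n(x)$ is torsion, then it is
zero.
\end{proposition}

\begin{proof}
Suppose $m\,\delta\sigma_n(x)=0$ with $m\geq1$. A value of $\beta_n$ at the row
$(x_1,x_2^m,x_3,\dots,x_n)$ has class $m\sigma_n(x)$, so it is approximable by
Proposition~\ref{prop:destab}. Its first row is
\[
u=(x_1,x_2^M,x_3,\dots,x_n),\qquad M=m(n-1)!.
\]
Hence $u$ is a limit of rows in $\Um_n(B_s)$. Fix $y$ with $u\cdot y=1$, and
choose $v\in\Um_n(B_s)$ such that every $(v_j-u_j)y_j$ lies in the image of
$sC$. Any row obtained from $u$ by replacing some entries with those of $v$ then
pairs with $y$ to a unit.

Write $v_1=z^M$ with $z\in B_s$. In $K_1(C_s)$ we have
\[
\begin{aligned}
\sigma_n(x)&=\sigma_n(z^M,x_2,v_3,\dots,v_n)\\
&=\sigma_n(z,x_2^M,v_3,\dots,v_n)\\
&=\sigma_n(z,v_2,v_3,\dots,v_n).
\end{aligned}
\]
The first equality is Proposition~\ref{prop:sigma}(2), applied one entry at a
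time with the row $(y_1,x_2^{M-1}y_2,y_3,\dots,y_n)$. The second is
Proposition~\ref{prop:sigma}(1), applied twice. The third is
Proposition~\ref{prop:sigma}(2) with the row $(z^{M-1}y_1,y_2,\dots,y_n)$.
Finally, $(z,v_2,\dots,v_n)$ is unimodular over $B_s$, so $\delta$ kills its
class.
\end{proof}

\begin{theorem}\label{thm:approx}
Let $g\in SL_r(C_s)$. If $\ch_i(\delta[g])=0$ for $2\leq i\leq r$, then $g$ is
approximable.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:decompose}, applied over $C_s$ without congruence conditions,
gives $[g]=\sum_{j=2}^r\sigma_j(x^{(j)})$ for suitable rows $x^{(j)}$. By
Corollary~\ref{cor:pure}, the image of $\delta\sigma_j(x^{(j)})$ in
$K_0(B,sB)_\Q$ is $\ch_j(\delta[g])=0$. So each $\delta\sigma_j(x^{(j)})$ is
torsion, and it is zero by Proposition~\ref{prop:torsion}. Thus $\delta[g]=0$,
and Proposition~\ref{prop:destab} applies.
\end{proof}

\section{The classification theorem}

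In this section we prove Theorem~A. Let $P,Q$ be projective modules of rank
$r\geq2$ over a ring $A$, and let $I$ be an ideal. Call an isomorphism
$\phi:P/IP\to Q/IQ$ \emph{unobstructed} if
\[
\ch_i(d(\phi))=0\quad\text{in }K_0(A,I)_\Q\qquad(2\leq i\leq r).
\]
We show that an unobstructed isomorphism extends across a stratum on which $P$
and $Q$ are free, and that the extension can be made unobstructed again.

\subsection{Extension across one stratum}

\begin{proposition}\label{prop:lift}
Let $B$ be root-closed and $s\in B$. Let $P,Q$ be projective $B$-modules of rank
$r$ with $P_s$ and $Q_s$ free, and let $\lambda:\det P\to\det Q$ be an
isomorphism. Every unobstructed isomorphism $\phi:P/sP\to Q/sQ$ with determinant
$\lambda\bmod s$ lifts to an isomorphism $P\to Q$ with determinant $\lambda$.
\end{proposition}

\begin{proof}
Lift $\phi$ to a homomorphism $\tilde\phi:P_C\to Q_C$. It is an isomorphism,
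because $s$ lies in the Jacobson radical of $C$. By Lemma~\ref{lem:det} we may
assume $\det\tilde\phi=\lambda$. Choose bases of $P_s$ and $Q_s$ whose exterior
products correspond under $\lambda$. The matrix $g$ of $\tilde\phi$ then lies in
$SL_r(C_s)$, and $\delta[g]=d(\phi)$ by Lemma~\ref{lem:delta}(1). By
Theorem~\ref{thm:approx}, $g$ is approximable.

Put $H=\Hom_B(P,Q)$. The image of $sH_C$ in $H\otimes C_s\cong M_r(C_s)$ is a
neighborhood of zero. So there is an isomorphism $P_s\to Q_s$ with determinant
$\lambda$ which agrees over $C_s$ with $\tilde\phi+s\chi$ for some $\chi\in H_C$.
These two maps patch to a homomorphism $\Phi:P\to Q$ lifting $\phi$.

Write $\det\Phi=v\lambda$. Then $v=1$ in $B_s$ and in $B/sB$, so $v-1$ is a
nilpotent element of $sB$. In particular $\Phi$ is an isomorphism.
Lemma~\ref{lem:det}, applied to the ideal $(v-1)$, corrects its determinant
without changing it modulo $s$.
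\end{proof}

\begin{proposition}\label{prop:correct}
Let $A$ be root-closed, let $J$ be an ideal, and let $I=J+sA$. Let $P,Q$ be
projective of rank $r$, with $P_s$ free. Suppose that $\phi:P/JP\to Q/JQ$ is an
isomorphism whose reduction modulo $I$ is unobstructed. Then there is an
automorphism $\alpha$ of $P/JP$, of determinant $1$, such that
$\phi\alpha^{-1}$ is unobstructed.
\end{proposition}

\begin{proof}
Put $B=A/J$. Since $P_s$ is free, there are an integer $N\geq1$ and maps
$u:P/JP\to B^r$ and $v:B^r\to P/JP$ with $uv=s^N$. The class
\[
\eta=\sum_{i=2}^r\ch_i(d(\phi))\in K_0(A,J)_\Q
\]
maps to zero in $K_0(A,I)_\Q$. By Lemma~\ref{lem:relative}(2) there are
$m\geq1$, $n\geq r$ and $h\in GL_n(B)$, congruent to $1$ modulo $s$, such that
$m\eta=\partial[h]$ in $K_0(A,J)_\Q$.

Replace $h$ by $hD(\det h)^{-1}\in SL_n(B)$. By Corollary~\ref{cor:pure} this
changes $\partial[h]$ only in weight $1$. Let $N'$ be as in
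Lemma~\ref{lem:decompose}. The reduction of $h$ modulo $s^{N'}$ is congruent to
$1$ modulo a nilpotent ideal, so it is elementary and lifts to $E_n(B)$. We may
therefore assume $h\equiv1\pmod{s^{N'}}$.

Lemma~\ref{lem:decompose} now gives $[h]=m\sum_{j=2}^n[b_j]$, with
$b_j\in SL_j(B)$ a value of $\beta_j$ congruent to $1$ modulo $s^N$. Comparing
weights by Corollary~\ref{cor:pure}, we find that $\partial[b_j]=\ch_j(\eta)$ in
$K_0(A,J)_\Q$ for $2\leq j\leq r$. So
\[
b=\prod_{j=2}^r(b_j\oplus1_{r-j})\in SL_r(B)
\]
satisfies $\partial[b]=\eta$ in $K_0(A,J)_\Q$.

Write $b=1+s^Nc$ and put $\alpha=1+vcu$. Since $b=1+u(vc)$ and
$\alpha=1+(vc)u$, the endomorphisms $\alpha\oplus1$ and $1\oplus b$ of
$P/JP\oplus B^r$ differ by elementary block operations. Hence $\alpha$ is
invertible and $[\alpha]=[b]$ in $K_1(B)$. In particular $\det\alpha=1$, and
$d(\phi\alpha^{-1})=d(\phi)-\eta$ in $K_0(A,J)_\Q$.
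\end{proof}

\subsection{Uniqueness}

\begin{theorem}\label{thm:unique}
Let $A$ be root-closed and let $P,Q$ be projective of rank $r$. If
$\det P\cong\det Q$ and $\ch_i(P)=\ch_i(Q)$ for $2\leq i\leq r$, then
$P\cong Q$.
\end{theorem}

\begin{proof}
We may assume $r\geq2$. Fix $\lambda:\det P\cong\det Q$. Choose
$s_1,\dots,s_k$ generating the unit ideal such that $P$ and $Q$ are free over
each $A_{s_j}$. Put $I_j=(s_1,\dots,s_j)$. By descending induction on $j$, we
construct unobstructed isomorphisms $\phi_j:P/I_jP\to Q/I_jQ$ with determinant
$\lambda$.

For $j=k$ both modules are zero, and $d(\phi_k)=[Q]-[P]$ in
$K_0(A,A)=K_0(A)$. So $\phi_k$ is unobstructed by hypothesis.

Suppose that $\phi_j$ is given, and put $B=A/I_{j-1}$. By naturality, $\phi_j$
is unobstructed for the pair $(B,s_jB)$. Proposition~\ref{prop:lift} lifts it to
an isomorphism over $B$ with determinant $\lambda$.
Proposition~\ref{prop:correct} modifies this lift to an unobstructed isomorphism
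$\phi_{j-1}$ with the same determinant. Since $I_0=0$, the map $\phi_0$ is an
isomorphism $P\to Q$.
\end{proof}

\subsection{Existence}

\begin{theorem}\label{thm:exist}
Let $A$ be root-closed, let $r\geq1$ and $L\in\Pic(A)$, and let
$\xi_i\in K_0(A)^{(i)}$ for $2\leq i\leq r$. There is a projective module $P$ of
rank $r$ with $\det P\cong L$ and $\ch_i(P)=\xi_i$ for $2\leq i\leq r$.
\end{theorem}

\begin{proof}
Classes of positive weight vanish over local rings. So there are
$s_1,\dots,s_k$ generating the unit ideal such that, over each $A_{s_j}$, the
module $L$ is free and all the $\xi_i$ vanish. We argue by induction on $k$, for
all root-closed rings at once. If $k=1$, take $P=A^r$.

Put $s=s_k$ and $C=(1+sA)^{-1}A$. The elements $s_1,\dots,s_{k-1}$ generate the
unit ideal of $C$, so the problem has a solution $P_C$ over $C$. By
Theorem~\ref{thm:unique}, $P_C$ becomes free over $C_s$. Choose a basis over
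$C_s$ whose exterior product corresponds to a generator of $L_s$. Patching $P_C$
with $A_s^r$ by this basis gives a projective $A$-module $P$ with
$\det P\cong L$. The error
\[
\eta=\sum_{i=2}^r(\xi_i-\ch_i(P))\in K_0(A)_\Q
\]
vanishes over $A_s$ and over $C$. So $m\eta=[W]-n$ for some $m\geq1$ and some
module $W$, of rank $n\geq r$, which is free over $A_s$ and over $C$.

Let $\bar\delta$ be the composite of $\delta$ with $K_0(A,sA)\to K_0(A)_\Q$. By
Lemma~\ref{lem:delta}(1), $m\eta=\bar\delta[h]$ for some $h\in GL_n(C_s)$.
Lemma~\ref{lem:decompose}, applied over $C_s$ without congruence conditions,
gives
\[
[h]=[D(\det h)]+m\sum_{j=2}^n[b_j],
\]
where $b_j$ is a value of $\beta_j$. By Corollary~\ref{cor:pure}, the matrix
$b=\prod_{j=2}^r(b_j\oplus1_{r-j})\in SL_r(C_s)$ satisfies $\bar\delta[b]=\eta$.

Patch $P_C$ with $A_s^r$ again, changing the basis over $C_s$ so that the
identity of $P_C$ has matrix $b$ from the old basis to the new one. The
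resulting module $P'$ has determinant $L$, because $\det b=1$. By
Lemma~\ref{lem:delta}(1), $[P']-[P]=\eta$ in $K_0(A)_\Q$. So $P'$ has the
required invariants.
\end{proof}

\section{Applications}

We now descend from $A^{\mathrm{rad}}$ to a finite extension, improve the
geometry of that extension, and compare with topology.

\subsection{Cancellation, splitting and efficient generation}

By a \emph{finite locally free cover} of $A$ we mean a faithfully flat algebra
which is finitely generated and projective as an $A$-module.

\begin{theorem}\label{thm:radical}
Let $A$ be any ring, and let $M$ and $P$ be projective modules of ranks $k$ and
$r$, with $1\leq k\leq r$. If $k=r$, assume $\det M\cong\det P$. The following
conditions are equivalent.
\begin{enumerate}
\item $M$ becomes a direct summand of $P$ over a radical extension of $A$.
\item $M$ becomes a direct summand of $P$ over a finite locally free cover of
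$A$.
\item $c_i([P]-[M])=0$ for all $i>r-k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2). Let $B$ be a finite locally free cover. Pullback to $B$
followed by transfer is multiplication by $[B]$. This class is a unit in
$K_0(A)_\Q$, since it has positive rank and classes of rank zero are nilpotent.
So $K_0(A)_\Q\to K_0(B)_\Q$ is injective. If $P_B\cong M_B\oplus M'$, then the
Chern classes of $[P]-[M]$ pull back to those of $M'$, which has rank $r-k$.
Thus (2) implies (3).

Assume (3), put $\xi=[P]-[M]$, and work over $A^{\mathrm{rad}}$. If $k=r$, then
$M\cong P$ by Theorem~A. If $k<r$, Theorem~A provides a module $M'$ of rank
$r-k$ with determinant $\det P\otimes(\det M)^{-1}$ and with
$c_i(M')=c_i(\xi)$ for $i\leq r-k$. By (3), this equality holds for all $i$. So
$M\oplus M'$ and $P$ have the same rank, determinant and Chern classes, and they
are isomorphic by Theorem~A. In both cases there is a split injection $M\to P$
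over $A^{\mathrm{rad}}$. It is defined, together with a retraction, over some
radical extension.
\end{proof}

Theorem~B consists of three special cases: the case $k=r$, the case $M=A$, and
the case where $P$ is free. If $k=r$ and $[P]-[M]$ is torsion, then
$\det P\otimes(\det M)^{-1}$ is a torsion line bundle, so it is trivial on a
$\mu_m$-torsor for some $m$. The equivalence of (2) and (3) therefore needs no
assumption on determinants.

For cancellation, the degree of the extension can be bounded uniformly.

\begin{corollary}\label{cor:uniform}
For every $d\geq1$ there is an integer $N(d)$ with the following property. Over
any noetherian ring $A$ of dimension at most $d$, two stably isomorphic
projective modules become isomorphic over a radical extension of degree at most
$N(d)$.
\end{corollary}

\begin{proof}
Let $P,Q$ be stably isomorphic of rank $r\geq1$. By Bass's cancellation theorem
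\cite{Bass}, we may assume $r\leq d$, and we have
$P\oplus A^d\cong Q\oplus A^d$. Both modules are generated by $2d$ elements, by
the Forster--Swan theorem. For each $r$ there is a ring which represents the
following data: two idempotent $2d\times2d$ matrices of rank $r$, and an
isomorphism between their images after adding a free module of rank $d$. Apply
Theorem~\ref{thm:radical} over this ring, and change the base to $A$.
\end{proof}

\subsection{\'Etale covers and smooth covers}

The perturbation used below in characteristic $p$ is a form of Abhyankar's
trick; compare \cite{Kedlaya,Achinger}.

\begin{theorem}\label{thm:etale}
Suppose that $A$, $M$ and $P$ satisfy the equivalent conditions of
Theorem~\ref{thm:radical}.
\begin{enumerate}
\item If $A$ is an $\F_p$-algebra, then $M$ becomes a direct summand of $P$ over
a finite \'etale cover of $A$.
\item If $A$ is smooth over a field $F$ of characteristic zero, then $M$ becomes
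a direct summand of $P$ over a finite locally free cover of $A$ which is smooth
over $F$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a split injection $M\to P$ over a radical extension
\[
B=A[t_1,\dots,t_n]/(f_1,\dots,f_n),\qquad
f_i=t_i^{m_i}-a_i(t_1,\dots,t_{i-1}),
\]
and lift it to a homomorphism $\Phi:M[t]\to P[t]$. The locus in $\A^n_A$ where
$\Phi$ is injective on fibers is open and contains $\Spec B$. So there is
$g\in A[t]$, congruent to $1$ modulo $(f_1,\dots,f_n)$, such that $\Phi$ is a
split injection over $A[t]_g$.

Give the variables positive weights which grow so fast that $t_i^{m_i}$ is the
term of highest weight in $f_i$. Let $h_1,\dots,h_n$ be multiples of $g$. For
large $q$, the term of highest weight in $f_i^q-h_i$ is $t_i^{qm_i}$. Hence
\[
B'=A[t]/(f_1^q-h_1,\dots,f_n^q-h_n)
\]
is free over $A$, with basis the monomials $\prod t_i^{\nu_i}$ for
$0\leq\nu_i<qm_i$. A prime of $B'$ containing $g$ would contain all the $f_i$,
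and so it would contain $1$. Thus $g$ is a unit in $B'$, and $\Phi$ is a split
injection over $B'$.

For (1), take $h_i=g^pt_i$ and let $q$ be a power of $p$. The Jacobian matrix of
the equations is $-g^p$ times the identity, so $B'$ is \'etale over $A$.

For (2), take $h_i=\gamma_ig$ with $\gamma\in F^n$. The integer $q$ can be
chosen independently of $\gamma$. Then $\Spec B'$ is the fiber over $\gamma$ of
the morphism
\[
(f_1^q/g,\dots,f_n^q/g):\Spec A[t]_g\longrightarrow\A^n_F.
\]
By generic smoothness, this fiber is smooth for general $\gamma$.
\end{proof}

In the setting of \cite{LY} we obtain the following statement. It is valid in
every corank and has no cohomological hypothesis.

\begin{corollary}\label{cor:smooth}
Let $X$ be a smooth affine variety over a field, let $E$ be a vector bundle of
rank $r$ on $X$, and let $1\leq k<r<N$.
\begin{enumerate}
\item The bundle $E$ splits off $k$ trivial line bundles on some smooth finite
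cover of $X$ if and only if $c_i(E)\in CH^i(X)$ is torsion for all $i>r-k$.
\item The bundle $E$ is generated by $N$ sections on some smooth finite cover of
$X$ if and only if $s_i(E)\in CH^i(X)$ is torsion for all $i>N-r$.
\end{enumerate}
In positive characteristic the cover can be chosen \'etale.
\end{corollary}

\begin{proof}
A finite cover of $X$ by a smooth variety is flat. Now combine
Theorems~\ref{thm:radical} and~\ref{thm:etale}.
\end{proof}

\begin{remark}\label{rem:sharp}
For $n\geq3$, the complex quadric $Q_{2n-1}$ is simply connected, and it carries
nontrivial stably trivial bundles; see \cite{AF14,LY} for their classification
in ranks $n-1$ and $n-2$. So the covers in our theorems cannot be omitted, and
in characteristic zero they cannot be chosen \'etale.

Affineness is also essential. The bundle $\mathcal O(1)\oplus\mathcal O(-1)$ on
$\mathbb P^1$ has the same class in $K_0$ as a trivial bundle, but no finite
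cover trivializes it. On a normal projective variety, a bundle trivialized by a
finite cover must be essentially finite \cite{AM}.
\end{remark}

\subsection{Complex realization}

We use the following case of a theorem of Bhatt \cite[Theorem~1.1]{Bhatt}. If
$Y$ is a scheme of finite type over $\C$ and $G$ is a finite abelian group, then
every class in $H^j_{\text{\'et}}(Y,G)$ with $j>0$ is killed by a finite
surjective morphism $Y'\to Y$.

\begin{theorem}\label{thm:top}
Let $X$ be a smooth complex affine variety, and let $\mathcal E$ be a
topological complex vector bundle of rank $r$ on $X(\C)$. The following
conditions are equivalent.
\begin{enumerate}
\item There is a finite surjective morphism $Y\to X$ such that the pullback of
$\mathcal E$ is isomorphic to the topological bundle underlying an algebraic
vector bundle.
\item For every $i$, the class $c_i(\mathcal E)$ lies in the image of
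$CH^i(X)_\Q\to H^{2i}(X(\C),\Q)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1), and let $E$ be the algebraic bundle. We may suppose that $Y$ is
integral. The pushforward of $c_i(E)\cap[Y]$ is an algebraic cycle on $X$ whose
cohomology class is $\deg(Y/X)\,c_i(\mathcal E)$ \cite[Chapter~19]{Fulton}. This
gives (2).

Assume (2), and lift $c_i(\mathcal E)$ to $a_i\in CH^i(X)_\Q=K_0(X)^{(i)}$.
Write $a_1=c_1(L_0)/m$ for a line bundle $L_0$. Bhatt's theorem, applied to the
Kummer class of $L_0$, gives a finite cover $\Spec A\to X$ on which
$L_0\cong L^{\otimes m}$ for some line bundle $L$. Apply Theorem~A over
$A^{\mathrm{rad}}$ and descend to a radical extension. We obtain a finite
surjective morphism $Y\to X$ and an algebraic bundle $E$ of rank $r$ on $Y$ with
$c_i(E)=a_i$ for $1\leq i\leq r$. The map from algebraic to topological
$K$-theory commutes with Adams operations. So $E$ and the pullback of
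$\mathcal E$ have the same rational topological Chern classes.

The classifying maps $Y(\C)\to BU(r)$ of these two bundles thus become homotopic
after composition with the rational equivalence
\[
(c_1,\dots,c_r):BU(r)\longrightarrow\prod_{i=1}^rK(\Q,2i).
\]
Its source and target are simply connected. Its homotopy fiber is connected, and
the homotopy groups $\pi_j$ of that fiber are torsion abelian groups. So its
Moore--Postnikov tower consists of principal fibrations with fibers
$K(\pi_j,j)$, for $j\geq1$.

Suppose that the two classifying maps are homotopic at stage $j-1$ of this
tower. At stage $j$ they differ by the action of a class in
$H^j(Y(\C),\pi_j)$. Since $Y(\C)$ has the homotopy type of a finite complex,
this class comes from a finite subgroup of $\pi_j$. By Artin's comparison
theorem and Bhatt's theorem, it dies on a further finite cover of $Y$. On that
cover the two maps are homotopic at stage $j$.

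All these covers have real dimension $2\dim X$. After $2\dim X+1$ steps, the two
maps are therefore homotopic as maps to $BU(r)$.
\end{proof}

\end{document}
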